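\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbf{E}}
\def\P{\mathbf{P}}
\def\M{\mathbf{M}}
\def\e{\mathbf{e}}
\def\bI{\mathbf{1}}
\def\cB{\mathcal{B}}
\def\cS{\mathcal{S}}
\def\cV{\mathcal{V}}
\def\eps{\varepsilon}
\def\sys{\operatorname{sys}}

\begin{document}

\title{Cauchy laws for lattice points in randomly placed polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We count the points of a fixed lattice in a large dilate $\lambda P$ of a fixed convex polytope in $\R^d$, $d\ge2$, after a uniformly random rigid motion. For every polytope and every lattice, we prove that the error term divided by $(\log\lambda)^{d-1}$ converges in law to a Cauchy distribution, whose scale is an explicit sum over the flags of $P$.
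\end{abstract}

\tableofcontents

\section{Introduction}

We study the number of lattice points in a large polytope whose position is random. Fix $d\ge2$, a convex polytope $P\subset\R^d$ of volume $|P|>0$, and a lattice $\Gamma\subset\R^d$ of covolume one. No Diophantine condition is imposed on $P$ or $\Gamma$. Let $\rho$ be Haar distributed in $SO(d)$, let $x$ be independent of $\rho$ and uniform on $\R^d/\Gamma$, and put
\[
D_\lambda:=\#\big(\lambda P\cap\rho(\Gamma+x)\big)-\lambda^d|P|.
\]

This model goes back to Kendall \cite{Ken48}, who studied the variance for planar ovals. For polytopes, Brandolini, Colzani and Travaglini \cite{BCT97} bounded the weak $L^1$ norm of $D_\lambda$ by $C(\log\lambda)^{d-1}$, and Skriganov \cite{Skr98} proved that $D_\lambda=O((\log\lambda)^{d-1+\eps})$ for almost every $\rho$. The question of the limit distribution in Kendall's model is posed in \cite{Sch26}.

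Cauchy limits are known in neighboring problems. Kesten \cite{Kes60} found one for circle rotations, and Dolgopyat and Fayad \cite{DF20} for toral translations and boxes of random shape. The closest result is due to Trevisan \cite{Tre21}, who treated $D_\lambda/\log\lambda$ when $P$ is a parallelogram in the plane and the lattice itself is Haar distributed. We know of no limit law for dilates of polytopes in dimension $d\ge3$, even for a Haar distributed lattice. When only the rotation is random, there is the further obstacle that the formulas of Siegel and Rogers, used in \cite{DF20}, do not apply.

To state the result we need some notation. A \emph{flag} is a chain of faces $\Phi=(F_0\subset\dots\subset F_d=P)$ with $\dim F_j=j$. Write $F_0=\{v_\Phi\}$. The \emph{direction} of $\Phi$ is $V=(V_1,\dots,V_d)$, where $V_j$ is the linear space parallel to $F_j$, and we then write $\Phi\parallel V$. Let $\cV$ be the finite set of directions. For each $V\in\cV$ fix an orthonormal frame $\nu_1,\dots,\nu_d$ with $V_j=\operatorname{span}(\nu_1,\dots,\nu_j)$. If $\Phi\parallel V$, the outer unit normal of $F_{j-1}$ in $F_j$ is $\pm\nu_j$, and $\epsilon_\Phi$ denotes the product of these $d$ signs. With $\mathrm{Ber}_d$ the Bernoulli polynomial and $\{\cdot\}$ the fractional part, set
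\[
H_V(y,\theta):=\frac{(-1)^{d+1}}{d!}\sum_{\Phi\parallel V}\epsilon_\Phi\,\mathrm{Ber}_d(\{\theta-y\cdot v_\Phi\}),
\qquad
\kappa:=\frac{2^{d-2}d^d}{\zeta(d)(d!)^2}.
\]
The function $H_V$ is almost periodic in $y\in\R^d$, and $\M_y$ denotes the mean value in this variable.

The plane needs one more definition. Identify $\R^2$ with $\mathbb C$, and let $\Lambda$ be the lattice dual to $\Gamma$. Two directions are \emph{related} if $V'_1=\beta V_1$ for some complex $\beta\ne0$ with $\beta\Lambda\subset\Lambda$. This is an equivalence relation, because the adjugate $\bar\beta$ also maps $\Lambda$ into itself. For $\Gamma=\Z^2$ it means that the angle between two sides has a rational or infinite tangent.

\begin{theorem}[Cauchy Limit Theorem for polytopes]\label{thm:main}
For every $d\ge2$, every $P$ and every $\Gamma$, there is $\sigma>0$ such that, as $\lambda\to\infty$,
\[
\frac{D_\lambda}{(\log\lambda)^{d-1}}\xrightarrow{d}\mathcal C_\sigma,
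\qquad\text{where }\ \E e^{iu\mathcal C_\sigma}=e^{-\sigma|u|}.
\]
If $d\ge3$, or if $d=2$ and no two distinct directions are related, then
\begin{equation}\label{sigma}
\sigma=\pi\kappa\sum_{V\in\cV}\M_y\int_0^1|H_V(y,\theta)|\,d\theta.
\end{equation}
In all cases $\sigma$ is given by \eqref{sigma2} below.
\end{theorem}

\noindent{\bf Remark:} For $d\ge3$ the limit does not depend on the lattice. Suppose that \eqref{sigma} applies and that no two faces of the same positive dimension are parallel. Each direction then comes from exactly two flags, so
\[
\sigma=\#\{\text{flags of }P\}\cdot\frac{\pi\kappa}{2\,d!}\int_0^1\!\!\int_0^1|\mathrm{Ber}_d(s)-\mathrm{Ber}_d(t)|\,ds\,dt.
\]
For such a polygon with $n$ sides, this is $n/(4\pi)$. Averaging Theorem \ref{thm:main} over $\Gamma$ gives the Cauchy law with scale \eqref{sigma} for a Haar distributed lattice, for every polytope in every dimension.

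\medskip

We follow the scheme by which Jung and Zhang \cite{JZ18} obtained stable laws for billiards with a flat cusp. They group a sum into heavy tailed excursions and replace each long excursion by an explicit profile. They then discard the smallest and largest terms. For the remaining terms they prove Poisson convergence, using Bernstein blocks and an estimate that excludes clusters. In our problem an excursion is a ray of Fourier modes that resonates with a flag. The reduction to resonant modes, with oscillating phases as marks, comes from \cite{Kes60,DF20}.

Their block argument rests on exponential mixing and a growth lemma, and we need substitutes for both. In place of mixing we use the fact that a small random rotation spreads a resonance over a box of large volume, in which a law of large numbers holds. Clusters are excluded by moving one resonance while another stays in place. For $d=2$ this cannot be done and clusters do occur. Only there do we use an equidistribution theorem from homogeneous dynamics.

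Section \ref{sec:prelim} contains the Fourier estimates and states the two main lemmas. Poisson convergence is proved in Section \ref{sec:poisson} and applied to truncated sums in Section \ref{sec:trunc}. Section \ref{sec:main} removes the truncation. The two lemmas are proved in Sections \ref{sec:cluster} and \ref{sec:average}. The constants $c,C>0$ never depend on $\lambda$. Outside Section \ref{sec:main} they may depend on the truncation parameter $\delta$.

\section{Preliminaries}\label{sec:prelim}

In every dimension, $\Lambda$ is the lattice dual to $\Gamma$ and $\Lambda_*$ is its set of primitive vectors. For a periodic function of $k\in\Lambda$, we denote by $\M_k$ the limit of its averages over the points of $\Lambda_*$ in large balls. We write
\[
\e(s):=e^{2\pi is},\qquad h(s):=\max(0,1-|s|),\qquad L:=\log\lambda,\qquad p:=L^{1-d}.
\]

\subsection{The Fourier transform of a polytope}

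For fixed $\rho$ we have, in $L^2(dx)$,
\begin{equation}\label{fourier}
D_\lambda=\sum_{k\in\Lambda\setminus\{0\}}\lambda^d\,\widehat{\bI}_P(\lambda\rho k)\,\e(k\cdot x),
\qquad \widehat{\bI}_P(\xi):=\int_P\e(-\xi\cdot y)\,dy.
\end{equation}
When a direction $V$ is understood, $\xi_j:=\xi\cdot\nu_j$, and $\pi_j$ is the orthogonal projection onto $V_j$. The Fourier series of the Bernoulli polynomial gives
\begin{equation}\label{HV}
H_V(y,\theta)=\sum_{j\ne0}\frac{A_V(jy)\,\e(j\theta)}{(-2\pi ij)^d},
\qquad A_V(y):=\sum_{\Phi\parallel V}\epsilon_\Phi\,\e(-y\cdot v_\Phi).
\end{equation}
The expansion over flags used in the next proof is classical; see \cite{BCT97,Skr98,DLR16}.

\begin{lemma}[Flag expansion]\label{lem:flag}
For all $\xi$,
\begin{equation}\label{majorant}
|\widehat{\bI}_P(\xi)|\le C\sum_{V\in\cV}\prod_{j=1}^d(1+|\pi_j\xi|)^{-1}.
\end{equation}
For large $S$, the sectors $\{|\xi_{j+1}|\ge S|\xi_j|>0\text{ for all }j<d\}$ of different directions are disjoint. In the sector of $V$,
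\begin{equation}\label{profile}
\widehat{\bI}_P(\xi)=\frac{A_V(\xi)+O(1/S)}{(-2\pi i)^d\,\xi_1\cdots\xi_d}.
\end{equation}
\end{lemma}

\begin{proof}
Let $F$ be a face and let $\pi_F$ be the projection onto the space parallel to it. If $\pi_F\xi\ne0$, the divergence theorem gives
\[
\int_F\e(-\xi\cdot y)\,dy=\frac1{-2\pi i}\sum_{F'}\frac{\xi\cdot\nu_{F,F'}}{|\pi_F\xi|^2}\int_{F'}\e(-\xi\cdot y)\,dy,
\]
where $F'$ runs over the facets of $F$ and $\nu_{F,F'}$ is the outer normal. Use this when $|\pi_F\xi|>1$, and the trivial bound otherwise. Induction on $\dim F$ gives \eqref{majorant}.

Now let $\xi$ lie in the sector of $V$, and let $V'\in\cV$. The space $V'_j$ contains a vector whose last nonzero coordinate in the frame of $V$ has index $m\ge j$. If $V'_j\ne V_j$, we can take $m>j$. For large $S$ this gives $|\pi'_j\xi|\ge c|\xi_m|$. Hence
\[
\prod_j|\pi'_j\xi|\ge cS\prod_j|\pi_j\xi|\qquad\text{for }V'\ne V,
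\]
which proves disjointness. Iterate the divergence formula down to the vertices. Flags with direction $V'\ne V$ contribute $O(1/(S|\xi_1\cdots\xi_d|))$. For the others, use $|\pi_j\xi|^2=\xi_j^2(1+O(S^{-2}))$.
\end{proof}

\subsection{First moments}

Let $\sys(\Delta)$ be the length of a shortest nonzero vector of a lattice $\Delta$.

\begin{lemma}[Mean number of lattice points]\label{lem:first}
Let $\Delta\subset\R^n$ be a lattice, $n\ge2$, and let $\Delta_0\subset\Delta\setminus\{0\}$. Let $K$ be a symmetric convex body with radial function $r_K$, and let $\rho$ be Haar distributed in $SO(n)$. Then
\begin{equation}\label{radial}
\E\,\#(\rho\Delta_0\cap K)=\int_{S^{n-1}}\#\{k\in\Delta_0:|k|\le r_K(\omega)\}\,d\omega
\le \frac{C_n|K|}{\sys(\Delta)^{n}},
\end{equation}
where $d\omega$ is the uniform probability measure.
\end{lemma}

\begin{proof}
Each $\rho k/|k|$ is uniform on the sphere, which gives the identity. By packing, at most $(3r/\sys(\Delta))^n$ nonzero vectors have length at most $r$. Finally, $\int r_K^n\,d\omega$ is a constant multiple of $|K|$.
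\end{proof}

\subsection{Resonances and cells}

Let $\cV_0:=\cV$ if $d\ge3$. If $d=2$, let $\cV_0$ contain one direction from each class of related directions, and take all frames positively oriented.

Fix a small $\delta>0$. For $V\in\cV$ put $\tau_j:=\log|\xi_j|$ and $z_V(\xi):=\xi_1\cdots\xi_d/p$. Let $\cS_V=\cS_V(\delta)$ be the set of $\xi$ with $\xi_d>0$, $\delta\le|z_V(\xi)|\le1/\delta$, and
\begin{equation}\label{simplex}
\tau_1\ge-(1-\delta)L,\qquad \tau_{j+1}\ge\tau_j+\delta L\quad(j<d).
\end{equation}
A vector $k\in\Lambda_*$ is \emph{resonant} if $\rho k\in\cS_V$ for some $V\in\cV_0$.

For $V\in\cV$ and $t\in\Z^d$, introduce the \emph{rescaled coordinates} $\bar\xi_j:=e^{-t_j}\xi_j$. Define a box and its \emph{shell} by
\[
B=B(V,t):=\{\max_j|\bar\xi_j|\le1\},\qquad
B^\circ:=\{\xi\in B:\min_j|\bar\xi_j|\ge e^{-2},\ \bar\xi_d>0\}.
\]
Each point lies in $O(1)$ shells. If $B^\circ$ meets $\cS_V$, then $|t_j|\le CL$ and $\sum_jt_j=\log p+O(1)$. So there are $O(L^{d-1})$ such boxes, each of volume comparable to $p$. By Lemma \ref{lem:first},
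\begin{equation}\label{mass}
\E\,\#(\rho\Lambda\cap\cS_V)=O(1).
\end{equation}
We call these boxes \emph{cells} when $V\in\cV_0$. Suppose that a fixed linear form in $t$, not proportional to $\sum_jt_j$, is restricted to an interval of length $l\ge1$. Then the number of cells that remain is
\begin{equation}\label{slab}
O(lL^{d-2}).
\end{equation}

We use the parameters
\[
W:=L^{1/4},\qquad U:=L^d,\qquad T:=L^{10d},\qquad G:=\log T,
\]
and the three \emph{levels}
\[
s_0(t):=t_d-t_1,\qquad s_1(t):=L+t_{d-1},\qquad s_2(t):=L+t_d.
\]
For $w\in\R^d$ put
\[
s(w,t):=\begin{cases}s_0(t),&w=0,\\ \max(s_0(t),s_1(t)),&w\in\R\nu_d\setminus\{0\},\\ s_2(t),&w\notin\R\nu_d.\end{cases}
\]
We will see that $e^{s(w,t)}$ bounds the speed at which a resonance carrying the phase $\e(\lambda w\cdot\xi)$ varies with $\rho$. On cells, $s_2\ge\max(s_0,s_1)+\delta L-2$.

A cell is \emph{regular} if the numbers $t_j-t_i$, $i<j$, are pairwise at least $G$ apart. The $n$th \emph{window} is the family of regular cells that have a level in $[(n-1)W,(n+2)W]$. Let $N_n$ be the number of $k\in\Lambda_*$ for which $\rho k$ lies in the shell of a cell of this window. There are $O(L/W)$ nonempty windows, and $\E N_n=O(W/L)$ by \eqref{slab}.

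\begin{lemma}[Absence of clusters]\label{lem:cluster}
As $\lambda\to\infty$,
\[
\sum_n\E\big(N_n\bI_{\{N_n\ge2\}}\big)\to0.
\]
\end{lemma}

\begin{lemma}[Local averages]\label{lem:average}
Fix $w\in\R^d$, an integer $Q\ge1$ and $C_0>0$. Let $B=B(V,t)$ be a cell with $|s_0(t)-s_1(t)|\ge G$. Let $a(k,\xi)$ be $Q\Lambda$-periodic in $k$, supported in $\xi\in B^\circ$, bounded by $C_0$, and $C_0$-Lipschitz in $\bar\xi$. Put
\[
F(\rho):=\sum_{k\in\Lambda_*}a(k,\rho k)\,\e(\lambda w\cdot\rho k),\qquad
m_F:=\frac{\bI_{\{w=0\}}}{\zeta(d)}\int\M_k a(k,\xi)\,d\xi.
\]
There is a skew-symmetric matrix $X$ of norm one such that
\[
\bar F(\rho):=\int F\big(\exp(\varphi Ue^{-s(w,t)}X)\rho\big)\,h(\varphi)\,d\varphi
\]
satisfies $\E|\bar F-m_F|=o(p)$, uniformly in $B$ and $a$.
\end{lemma}

\section{First step: Poisson convergence of the resonances}\label{sec:poisson}

A \emph{test function} is a function $g(k,z,y)=\mathcal G(k,z,y\cdot v_1,\dots,y\cdot v_m)$, where $v_1,\dots,v_m\in\R^d$ and $\mathcal G$ is Lipschitz on $(\Lambda/Q\Lambda)\times\R\times(\R/\Z)^m$ for some $Q$. We require that $|1+\mathcal G|\le1$, and that $\mathcal G=0$ unless $\delta\le|z|\le1/\delta$.

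Let $\Delta_\delta\subset\R^{d-1}$ be defined by $t_1\ge-1+\delta$ and $t_{j+1}\ge t_j+\delta$ for $j<d$, where $t_d:=-t_1-\dots-t_{d-1}$. The substitution $t_j\mapsto t_j+1$ shows that $|\Delta_0|=d^{d-1}/((d-1)!\,d!)$. Hence
\[
\kappa_\delta:=2^{d-2}|\Delta_\delta|/\zeta(d)\longrightarrow\kappa\qquad\text{as }\delta\to0.
\]
The next result says that the generating functional of the resonances converges to that of a marked Poisson process.

\begin{proposition}[Poisson convergence]\label{prop:poisson}
For any test functions $g_V$, $V\in\cV_0$,
\[
\E\prod_{V\in\cV_0}\prod_{\substack{k\in\Lambda_*\\ \rho k\in\cS_V}}\big(1+g_V(k,z_V(\rho k),\lambda\rho k)\big)
\longrightarrow\exp\Big(\kappa_\delta\sum_{V\in\cV_0}\int_\R\M_k\M_y\,g_V\,dz\Big).
\]
\end{proposition}

\begin{proof}
We repeatedly use the inequality $|\prod a_i-\prod b_i|\le\sum|a_i-b_i|$ for numbers in the unit disc. By \eqref{mass} we may replace $\mathcal G$ by a Fej\'er mean in its periodic variables. Thus we assume that
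\[
g_V(k,z,y)=\sum_wg_{V,w}(k,z)\,\e(w\cdot y)
\]
is a finite sum over distinct $w\in\R^d$.

\emph{Small blocks.} Let $\mathcal E$ be the set of $\tau\in\R^d$ for which at least one of the following holds:
\begin{itemize}
\item an inequality in \eqref{simplex} fails;
\item some $s_i(\tau)$ is within $2G$ of $W\Z$;
\item $|s_0(\tau)-s_1(\tau)|\le2G$;
\item two of the numbers $\tau_j-\tau_i$, $i<j$, are within $2G$ of each other.
\end{itemize}
Put $\chi(\tau):=\min(1,\operatorname{dist}(\tau,\mathcal E))$. By \eqref{slab}, the part of $\cS_V$ where $\chi<1$ is covered by $O(L^{d-1}G/W)$ cells. So multiplying $g_V$ by $\chi$ changes the expectation by $o(1)$.

\emph{Large blocks.} For $\xi\in\cS_V$, $V\in\cV_0$, define
\begin{align*}
\Psi_w(k,\xi)&:=\chi(\tau)\,g_{V,w}(k,z_V(\xi))\,\e(\lambda w\cdot\xi),\\
\Psi^n(k,\xi)&:=\sum_w\Psi_w(k,\xi)\,\bI_{\{s(w,\tau)\le nW\}},
\end{align*}
and let both vanish elsewhere. At a given $\xi$, the set of retained $w$ is empty or is one of the subspaces $\{0\}$, $\R\nu_d$, $\R^d$. Retaining the frequencies in a subspace amounts to averaging $g_V$ over translations of $y$ orthogonal to that subspace. Hence $|1+\Psi^n|\le1$. Let
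\[
\Pi_n:=\prod_{k\in\Lambda_*}(1+\Psi^n(k,\rho k)).
\]
Then $\Pi_0=1$, and for some $n_*=O(L/W)$ the product $\Pi_{n_*}$ is the one we must evaluate.

Let $\cB_n$ be the set of $\xi\in\bigcup_{V\in\cV_0}\cS_V$ with $\chi(\tau)>0$ and some $s_i(\tau)\in(nW,(n+1)W)$. At most $N_n$ primitive vectors fall in $\cB_n$, and $\Psi^{n+1}=\Psi^n$ outside $\cB_n$. Put
\[
R_n:=\prod_{\rho k\notin\cB_n}(1+\Psi^n(k,\rho k)),\qquad
\Sigma_n:=\sum_{k\in\Lambda_*}(\Psi^{n+1}-\Psi^n)(k,\rho k).
\]
Then
\begin{equation}\label{step}
|\Pi_{n+1}-\Pi_n-R_n\Sigma_n|\le CN_n\bI_{\{N_n\ge2\}},\qquad |R_n-\Pi_n|\le2N_n.
\end{equation}

\emph{The factor $R_n$ varies slowly.} Let $X$ be skew-symmetric of norm one. Along the flow $\xi\mapsto e^{\varphi X}\xi$ in $\cS_V$, each $\tau_j$ has derivative $O(e^{s_0(\tau)})$. The phase $\lambda w\cdot\xi$ has derivative $O(\lambda|\xi_d|)$. If $w\in\R\nu_d$, this improves to $O(\lambda|\xi_{d-1}|)$, because $\nu_d\cdot X\nu_d=0$. So $\Psi_w$ has derivative $O(e^{s(w,\tau)})$. The indicator functions in $\Psi^n$ and $R_n$ create no jumps, since $\chi$ vanishes near the block boundaries. By \eqref{mass} and the invariance of Haar measure,
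\begin{equation}\label{slow}
\E|R_n(e^{\varphi X}\rho)-R_n(\rho)|\le C|\varphi|e^{nW}.
\end{equation}

\emph{Decorrelation.} Split each $\Psi_w$ by the partition of unity
\[
1=\sum_{t\in\Z^d}\prod_jh(\tau_j-t_j+1).
\]
This writes $\Sigma_n$ as a sum of functions $F$ as in Lemma \ref{lem:average}, indexed by pairs $(B,w)$. For each nonzero $F$, the definition of $\mathcal E$ shows that $B$ belongs to the $n$th window, that $|s_0(t)-s_1(t)|\ge G$, and that $s(w,t)\ge nW+G$. Each pair $(B,w)$ occurs for only one $n$, and there are $O(1/p)$ pairs in all.

Let $N_B:=\#(\rho\Lambda_*\cap B^\circ)$, so that $|F|\le CN_B$. In $\E(R_n\bar F)$, move the rotation from $F$ to $R_n$ by invariance of Haar measure. Then \eqref{slow} gives
\[
|\E(R_nF)-\E(R_n\bar F)|\le CU/T+C\,\E\big(N_B\bI_{\{N_B\ge2\}}\big).
\]
Here $U/T=o(p)$. Summed over the window, the last terms are at most $C\E(N_n\bI_{\{N_n\ge2\}})$. Also $\E(R_n\bar F)=m_F\E R_n+o(p)$ by Lemma \ref{lem:average}.

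Let $m_n=O(W/L)$ be the sum of the numbers $m_F$ that occur for $n$. The preceding estimates, \eqref{step} and Lemma \ref{lem:cluster} give
\[
\sum_n|\E\Pi_{n+1}-(1+m_n)\E\Pi_n|\to0.
\]
Since $\sum_n|m_n|=O(1)$ and $\max_n|m_n|\to0$, it follows that $\E\Pi_{n_*}=\exp(\sum_nm_n)+o(1)$. Finally,
\[
\sum_nm_n=\frac1{\zeta(d)}\sum_{V\in\cV_0}\int_{\cS_V}\chi(\tau)\,\M_kg_{V,0}(k,z_V(\xi))\,d\xi.
\]
In each orthant, $d\xi=p\,dz\,d\tau_1\cdots d\tau_{d-1}$. Each sign of $z$ arises from $2^{d-2}$ orthants with $\xi_d>0$. For fixed $z$, the range of $(\tau_1,\dots,\tau_{d-1})/L$ converges to $\Delta_\delta$. As $g_{V,0}=\M_yg_V$, the sum has the stated limit.
\end{proof}

\section{Second step: truncated sums}\label{sec:trunc}

In the plane, a resonance for one direction forces resonances for the related directions, so we group these together. Let $d=2$, let $V\in\cV_0$, and list its class as $V^a=\beta_aV$, where $\beta_a\Lambda\subset\Lambda$ and $\beta_1=1$. Give $V^a$ the frame of $V$ multiplied by $\beta_a/|\beta_a|$. For $k\in\Lambda_*$ write
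\[
\beta_ak=c_a(k)\,k_a,\qquad k_a\in\Lambda_*,\quad c_a(k)\in\mathbb N.
\]
The map $k\mapsto k_a$ is a bijection of $\Lambda_*$. Multiplication by $\bar\beta_a$ shows that $c_a(k)$ divides the integer $|\beta_a|^2$. So $c_a(k)$ depends only on $k$ modulo $Q\Lambda$, where $Q:=\prod_a|\beta_a|^2$. Since $\rho$ commutes with $\beta_a$, the coordinates of $\rho k_a$ in the frame of $V^a$ equal $|\beta_a|/c_a(k)$ times those of $\rho k$ in the frame of $V$.

For $d\ge3$ we use the same notation with the single index $a=1$, so that $\beta_1=c_1=1$ and $k_1=k$. In all cases, set
\begin{equation}\label{Htilde}
\tilde H_V(k,y,x):=\sum_a\frac{c_a(k)^2}{|\beta_a|^2}\,H_{V^a}\Big(\frac{\beta_ay}{c_a(k)},\,k_a\cdot x\Big).
\end{equation}
Let $\psi:\R\to[0,1]$ be even and Lipschitz, equal to one for $2\delta\le|z|\le1/(2\delta)$, and zero unless $\delta\le|z|\le1/\delta$. The truncated sum is
\[
Z_\delta:=\sum_{V\in\cV_0}\sum_{\substack{k\in\Lambda_*\\ \rho k\in\cS_V}}\frac{\psi(z_V(\rho k))}{z_V(\rho k)}\,\tilde H_V(k,\lambda\rho k,x).
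\]

\begin{theorem}[Compound Poisson limit for truncated sums]\label{thm:trunc}
For every $u\in\R$,
\[
\lim_{\lambda\to\infty}\E e^{iuZ_\delta}
=\exp\Big(\kappa_\delta\sum_{V\in\cV_0}\int_\R\M_k\M_y\int\Big(\cos\frac{u\psi(z)\tilde H_V}{z}-1\Big)dx\,dz\Big).
\]
\end{theorem}

\begin{proof}
Put
\[
g_V(k,z,y):=\int\exp\big(iu\psi(z)\tilde H_V(k,y,x)/z\big)\,dx-1.
\]
The joint law of the phases $k_a\cdot x$ is determined by the integer relations among the $k_a$. These are the relations among the numbers $\beta_a/c_a(k)$. Hence $g_V$ depends on $k$ only modulo $Q\Lambda$. Extended by zero to the classes that contain no primitive vector, it is a test function.

Let $k^{(1)},\dots,k^{(r)}$ be the resonant vectors, ordered by length. By \eqref{mass}, $r$ is tight. By \eqref{slab}, with probability tending to one each of them lies in the shell of a regular cell. By Lemma \ref{lem:cluster} applied to the level $s_2$, with probability tending to one we also have
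\begin{equation}\label{lacunary}
|k^{(i+1)}|\ge e^{W/2}|k^{(i)}|\qquad(i<r).
\end{equation}

Fix such a $\rho$. Then $e^{iuZ_\delta}$ is a product of $r$ factors of modulus one, and the $i$th factor is a uniformly Lipschitz function of the phases $k^{(i)}_a\cdot x$. Approximate each factor uniformly by its Fej\'er mean of a fixed large degree. The frequencies in $x$ of the $i$th approximant have the form $\beta k^{(i)}$, with $\beta$ in a fixed finite set of scalars. For bounded $r$ and large $\lambda$, \eqref{lacunary} shows that a sum of such frequencies, one for each $i$, vanishes only if all of them do. So the integral in $x$ of the product of the approximants is the product of their integrals.

Therefore $\E e^{iuZ_\delta}$ differs by $o(1)$ from the expectation in Proposition \ref{prop:poisson}. In the limit given there, the imaginary part of $g_V$ is odd in $z$ and drops out.
\end{proof}

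\section{Proof of the main theorem}\label{sec:main}

In this section constants are independent of $\delta$.

\begin{lemma}[The discarded modes are negligible]\label{lem:discard}
For every $\eta\in(0,1)$,
\[
\lim_{\delta\to0}\limsup_{\lambda\to\infty}\P(|pD_\lambda-Z_\delta|>\eta)=0.
\]
\end{lemma}

\begin{proof}
Put $\eps:=\sqrt\delta$. Expand \eqref{Htilde} and use the bijections $k\mapsto k_a$. This gives
\[
Z_\delta=\sum_{V\in\cV}\sum_{k\in\Lambda_*}\gamma_V(k,\rho)\,\frac{H_V(\lambda\rho k,k\cdot x)}{z_V(\rho k)}
\]
with weights $\gamma_V\in[0,1]$. For small $\delta$ and large $\lambda$, the weight is one if $\rho k\in\cS_V(\eps)$, and zero if $\rho k\notin\cS_V(\delta^2)$.

Group the terms of \eqref{fourier} according to the lines $\R k$, $k\in\Lambda_*$. For fixed $\rho$, this writes $pD_\lambda-Z_\delta$ as an orthogonal sum in $L^2(dx)$. Let $q_k(\rho)$ be the norm of the term belonging to $\R k$. Chebyshev's inequality in $x$ gives
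\begin{equation}\label{cheb}
\P(|pD_\lambda-Z_\delta|>\eta)\le\eta^{-2}\,\E\sum_{k\in\Lambda_*}\min(1,q_k^2).
\end{equation}
If $\pm\rho k\in\cS_V(\eps)$ for some $V$, then $q_k\le C\lambda^{-\eps}/\eps$ by \eqref{HV} and \eqref{profile}. By \eqref{mass}, these $k$ contribute $o(1)$.

For the other $k$ we use
\[
\Omega_V(\xi):=p\prod_{j=1}^d(\lambda^{-1}+|\pi_j\xi|)^{-1}.
\]
Its last factor shows that $\Omega_V(m\xi)\le2\Omega_V(\xi)/|m|$ for integers $m\ne0$ and $|\xi|\ge1/\lambda$. Also $1/|z_V|\le C\Omega_V$ on $\cS_V(\delta^2)$. With \eqref{majorant}, this gives $q_k\le C\sum_V\Omega_V(\rho k)$. It remains to bound, for each $V$,
\begin{equation}\label{rest}
\E\sum_{k:\ \pm\rho k\notin\cS_V(\eps)}\min(1,\Omega_V(\rho k)^2).
\end{equation}

Classify $\xi$ by the integers $t_j:=\lceil\log(\lambda^{-1}+|\pi_j\xi|)\rceil$. Then $-L\le t_1\le\dots\le t_d$ and $\xi\in B(V,t)$. Put $y:=e^{t_1+\dots+t_d}/p$, which runs over a geometric progression. By Lemma \ref{lem:first}, each $t$ contributes at most $Cp\min(y,1/y)$ to \eqref{rest}. At most $CL^{d-1}(1+|\log y|)^{d-1}$ vectors $t$ give the same $y$. So the ranges $y>\eps^{-1/2}$ and $y<\eps^{1/2}$, which hold the smallest and the largest terms, contribute $O(\eps^{1/4})$.

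Now let $\eps^{1/2}\le y\le\eps^{-1/2}$. If $t_1>-(1-2\eps)L$ and all gaps $t_{j+1}-t_j$ exceed $2\eps L$, then $e^{t_j-2}\le|\xi_j|\le e^{t_j}$ for large $\lambda$. Hence $\pm\xi\in\cS_V(\eps)$, and such $t$ do not occur in \eqref{rest}. For each $y$ there are only $O(\eps L^{d-1})$ other vectors $t$, and their total contribution is $O(\eps)$. Thus the upper limit of \eqref{cheb} is $O(\eta^{-2}\eps^{1/4})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For real $b$ we have $\int_\R(\cos(b/z)-1)\,dz=-\pi|b|$. The integrand in Theorem \ref{thm:trunc} is bounded in modulus by $\min(2,Cu^2/z^2)$. So as $\delta\to0$, the limit in that theorem tends to $e^{-\sigma|u|}$, where
\begin{equation}\label{sigma2}
\sigma=\pi\kappa\sum_{V\in\cV_0}\M_k\M_y\int|\tilde H_V(k,y,x)|\,dx.
\end{equation}
Lemma \ref{lem:discard} now gives $\E e^{iupD_\lambda}\to e^{-\sigma|u|}$. When every class has one element, \eqref{sigma2} reduces to \eqref{sigma}.

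It remains to check that $\sigma>0$. The vectors $k_a$ are pairwise nonparallel, so the Fourier coefficient of $x\mapsto\tilde H_V(k,y,x)$ at $k$ is $A_V(y)/(-2\pi i)^d$. A flag is determined by its vertex and its direction, since $F_j=P\cap(v_\Phi+V_j)$. Thus $A_V$ is a nonempty sum of distinct characters with coefficients $\pm1$, and $\M_y|A_V|\ge1$.
\end{proof}

\section{Proof of Lemma \ref{lem:cluster}: absence of clusters}\label{sec:cluster}

All cells in this section are regular. We say that $k\in\Lambda_*$ \emph{hits} $B$ if $\rho k\in B^\circ$. Two distinct vectors that hit cells are never parallel, because $\xi_d>0$ on shells and the sectors of Lemma \ref{lem:flag} are disjoint. Each cell lies in $O(1)$ windows, and by \eqref{slab} it shares a window with $O(WL^{d-2})$ cells.

\subsection{Isolation of hits for $d\ge3$}

Let $\Lambda_k$ be the orthogonal projection of $\Lambda$ onto $k^\perp$. Call $k\in\Lambda_*$ \emph{good} if
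\[
|k|\sys(\Lambda_k)^{d-1}\ge L^{-1/4}.
\]
If $|k|\le r$ and $k$ is not good, then $k$ lies in a primitive sublattice of rank two and covolume at most $A$, where $A^{d-1}=L^{-1/4}r^{d-2}$. Schmidt \cite{Sch68} proved that $\Z^d$ has $O(b^d)$ primitive rank two sublattices of covolume at most $b$. The same bound holds for $\Lambda$ by a linear change of variables. A rank two lattice of covolume $b\le A$ has at most $2+Cr^2/b\le C'r^2/b$ primitive vectors of length at most $r$. Summing over dyadic $b$, we find at most $Cr^2A^{d-1}=CL^{-1/4}r^d$ vectors of length at most $r$ that are not good. By the identity in \eqref{radial}, the expected number of such vectors that hit a given cell is $O(L^{-1/4}p)$.

Put $M:=L^{d-3/2}$. For a cell $B$, let $B^{(0)}:=M^{1/d}B$. For $1\le i<d$, let $B^{(i)}$ be the box $3B$ with its $i$th side multiplied by $M$. All these boxes have volume $O(L^{-1/2})$. A hit of $B$ by $k$ is \emph{isolated} if $k$ is good and every point of $\rho\Lambda$ in $\bigcup_iB^{(i)}$ is a multiple of $\rho k$.

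Let $k$ be good and condition on $\rho k=\xi\in B$. Then $\rho\Lambda_k$ is a uniformly rotated lattice in $\xi^\perp$. If the hit is not isolated, this lattice has a nonzero point in the projection of some $B^{(i)}$ onto $\xi^\perp$. The length of the chords of $B^{(i)}$ parallel to $\xi$ is a concave function on this projection, and is at least $2|\xi|$ at the origin. So the projection has $(d-1)$-dimensional volume at most $C|B^{(i)}|/|k|$. By Lemma \ref{lem:first} in dimension $d-1$, the conditional probability that the hit is not isolated is $O(L^{-1/4})$.

Summing over cells, the expected total number of hits that are not isolated is $O(L^{-1/4})$. Let $N_n'$ count the vectors with an isolated hit in the $n$th window. Then
\[
N_n\bI_{\{N_n\ge2\}}\le2(N_n-N_n')+N_n'(N_n'-1).
\]
A cell has at most one isolated hit. Let $E_{B,B'}$ be the event that $B$ and $B'$ have isolated hits by different vectors. It suffices to prove that
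\begin{equation}\label{pairs}
\sum_{B,B'\text{ in a common window}}\P(E_{B,B'})\to0.
\end{equation}

\subsection{Pairs of hits for $d\ge3$}

Let $B=B(V,t)$ and $B'=B(V',t')$. We prove two bounds. The first uses a covering argument familiar from nondivergence estimates, as in \cite{KM98}.

\begin{lemma}[Rotation about one hit]\label{lem:weak}
For all $B$ and $B'$, we have $\P(E_{B,B'})\le CpM^{-1/(2d)}$.
\end{lemma}

\begin{proof}
Assume $t_d\le t'_d$. Fix a good $k$ and condition on $\rho k=\xi\in B^\circ$. Choose an orthonormal basis $f_1,\dots,f_{d-1}$ of $\xi^\perp$. The conditional law of $\rho$ is invariant under the circle of rotations in each plane $\operatorname{span}(f_a,f_b)$.

Suppose that $k'\ne k$ hits $B'$, and put $\xi':=\rho k'$. We claim that one of these circles carries $\xi'$ out of $B'^{(0)}$. Suppose not. Let $r\ge\sys(\Lambda_k)$ be the length of the projection of $\xi'$ onto $\xi^\perp$, and choose $a$ with $|\xi'\cdot f_a|\ge r/\sqrt{d-1}$. Every orbit of $\xi'$ in a plane containing $f_a$ has at least this radius. Since $B'^{(0)}$ is symmetric and convex, it contains $\pm rf_b/\sqrt{d-1}$ for all $b$. It therefore contains the disc of radius $r/(d-1)$ in $\xi^\perp$.

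As $d-1\ge2$, this disc has a radius orthogonal to $\nu'_d$. Hence $r\le CM^{1/d}e^{t'_{d-1}}=o(|\xi'|)$, and the component of $\xi'$ along $\xi$ has length at least $|k'|/2\ge c|k|$. The cone over the disc with apex $\xi'$ then gives
\[
|B'^{(0)}|\ge c|k|r^{d-1}\ge cL^{-1/4}.
\]
This contradicts $|B'^{(0)}|=O(L^{-1/2})$ and proves the claim.

Now fix one of the circles $(r_\varphi)$ and one coset $(r_\varphi\rho)$. Let $\mathcal A$ be the set of angles $\varphi$ at which $B'$ has an isolated hit by a vector $k'$ whose orbit leaves $B'^{(0)}$. To such an angle attach the line $\R k'$ and the maximal arc $I\ni\varphi$ on which the orbit stays in $B'^{(0)}$. By isolation, each of the resulting arcs contains a point that lies in none of the others. If three arcs have a common point, one is covered by the other two. So no three of our arcs meet, and their total length is at most $4\pi$.

Each rescaled coordinate of $r_\varphi\rho k'$ has the form $f(\varphi)=a_0+a_1\cos\varphi+a_2\sin\varphi$. The Tur\'an--Nazarov inequality \cite{Naz94} states that
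\[
\sup_I|f|\le(C|I|/|E|)^2\sup_E|f|\qquad\text{for measurable }E\subset I.
\]
At an endpoint of $I$, one of these coordinates has modulus $M^{1/d}$. So the part of $I$ on which the orbit lies in $B'$ has measure at most $CM^{-1/(2d)}|I|$. Hence $|\mathcal A|\le CM^{-1/(2d)}$. Integrate over cosets, and sum over the circles and over $k$. Lemma \ref{lem:first} gives the result.
\end{proof}

The second bound uses a flow that moves one of the two lattice configurations much faster than the other. A similar device is used for multiple mixing in \cite{BEG20}. Let $m:=d(d-1)/2$. List the numbers $t_j-t_i$, $i<j$, as $\alpha_1>\dots>\alpha_m$, and define $\alpha'_1>\dots>\alpha'_m$ in the same way from $t'$.

\begin{lemma}[Shearing one hit]\label{lem:strong}
If $|\alpha_a-\alpha'_a|>G$ for some $a$, then $\P(E_{B,B'})\le Cp/M$.
\end{lemma}

\begin{proof}
Assume $\alpha'_a>\alpha_a+G$. Let $X_1,\dots,X_m$ be the generators of the rotations in the coordinate planes of $V$, ordered like the $\alpha$'s. Define $X'_1,\dots,X'_m$ likewise. Both lists are bases of the skew-symmetric matrices, so there is a nonzero
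\[
X\in\operatorname{span}(X_a,\dots,X_m)\cap\operatorname{span}(X'_1,\dots,X'_a).
\]
The choice depends only on $V$, $V'$, $a$ and the two orderings. Thus $X$ can be taken from a fixed finite set.

Passing to rescaled coordinates multiplies the $(i,j)$ entry of a matrix by $e^{t_j-t_i}$. In the coordinates of $B$ we get $\|X\|\le Ce^{\alpha_a}$. In the coordinates of $B'$, regularity shows that one entry dominates. That is, $X=b(E_{ij}+O(1/T))$, where $E_{ij}$ is a matrix unit, $i<j$ and $|b|\ge ce^{\alpha'_a}$. Put $Y:=X/b$. For $|\varphi|\le M$, Duhamel's formula gives
\[
e^{\varphi Y}=\begin{cases}I+O(M/T)&\text{in the coordinates of }B,\\ I+\varphi E_{ij}+O(M^3/T)&\text{in the coordinates of }B'.\end{cases}
\]

Let $\mathcal A(\rho):=\{\varphi\in[0,M]:e^{\varphi Y}\rho\in E_{B,B'}\}$. If this set is nonempty, then $\rho\Lambda$ has a nonzero point in $2B$, an event of probability $O(p)$. Suppose that $\varphi_1,\varphi_2\in\mathcal A(\rho)$, with isolated hits of $B'$ by $k_1$ and $k_2$. Then $e^{\varphi_1Y}\rho k_2\in B'^{(i)}$, so $k_2=\pm k_1$. Between the two times, the $i$th rescaled coordinate of this vector changes by at least $e^{-2}|\varphi_1-\varphi_2|-o(1)$. Hence $|\varphi_1-\varphi_2|\le C$, and
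\[
M\,\P(E_{B,B'})=\E|\mathcal A(\rho)|\le Cp.\qedhere
\]
\end{proof}

Fix $B$. If Lemma \ref{lem:strong} does not apply to $B'$, then every gap $t'_{j+1}-t'_j$ is within $G$ of some $\alpha_a$. This leaves $O(G^{d-1})$ cells $B'$, for which we use Lemma \ref{lem:weak}. So the sum in \eqref{pairs} is at most
\[
C\big(G^{d-1}M^{-1/(2d)}+WL^{d-2}/M\big)\longrightarrow0.
\]
This proves Lemma \ref{lem:cluster} for $d\ge3$.

\subsection{The planar case}

Let $d=2$. A symmetric box of area $o(1)$ cannot contain two independent lattice vectors, so each cell has at most one hit. It again suffices to prove \eqref{pairs}, where $E_{B,B'}$ now means that $B$ and $B'$ are hit by different vectors. Assume $j:=t'_2-t_2\ge0$.

There are $O(e^{2t_2})$ vectors that can hit $B$. Each does so only for $\rho$ in an arc of length $O(pe^{-2t_2})$, centered at the rotation that aligns it with $\nu_2$. These centers are $ce^{-2t_2}$-separated. The same statements hold for $B'$. An arc for $B$ therefore meets $O(1+pe^{2j})$ arcs for $B'$, and
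\[
\P(E_{B,B'})\le Cp\,(e^{-2j}+p).
\]
So the pairs with $j\ge J$ contribute $O(e^{-2J}+Wp)$ to \eqref{pairs}. It remains to show that $\P(E_{B,B'})=o(p)$ when $j<J$, with $J$ fixed.

If $V=V'$, both cells lie in a box of area $O_J(p)$, and the event is empty. If $V\ne V'$, let $\beta$ be the rotation taking the frame of $V$ to that of $V'$. Since the directions are unrelated, no nonzero real multiple of $\beta^{-1}\Lambda$ is contained in $\Lambda$. Put $A:=\operatorname{diag}(e^{t_2},e^{-t_2})$ in the frame of $V$. We use the following consequence of Ratner's theorem, due to Marklof and Str\"ombergsson \cite{MS14}. For two lattices that are incommensurable in this sense, the law of
\begin{equation}\label{joint}
(A\rho\Lambda,\ A\rho\beta^{-1}\Lambda)
\end{equation}
converges, as $t_2\to\infty$, to the product of two Haar measures on the space of unimodular lattices. Note that $t_2\ge cL$ on cells.

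Let $\mathcal K$ be the set of $k$ that, for some $\rho$, hit $B$ while some $k'$ hits $B'$. For such a pair, $|\det(k,\beta^{-1}k')|\le C_Jp$. Let $\rho$ be within $c'e^{-2t_2}$ of the rotation that aligns $k$ with $\nu_2$. Then the two lattices in \eqref{joint} contain vectors $v,v'$ with lengths in $[1/C_J,C_J]$ and $|\det(v,v')|\le C_Jp$. For small $c'$, these arcs of rotations are disjoint for different $k$.

For $\eta>0$, the pairs of lattices containing vectors of such lengths with $|\det(v,v')|\le\eta$ form a closed set. Siegel's mean value theorem says that the Haar mean of the number of nonzero lattice points in a set is its area. Hence the product measure of this closed set tends to zero with $\eta$. We conclude that $\#\mathcal K=o(e^{2t_2})$, so
\[
\P(E_{B,B'})\le Cpe^{-2t_2}\,\#\mathcal K=o(p).
\]
This completes the proof of Lemma \ref{lem:cluster}.\qed

\section{Proof of Lemma \ref{lem:average}: local averages}\label{sec:average}

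\subsection{A law of large numbers}

Rotations do not change $|k|$. For this reason the phases with $w\in\R\nu_d$, which occur already for a cube, require an exponential sum estimate.

\begin{lemma}[Lengths of lattice vectors]\label{lem:vdc}
Fix $A\ge1$. As $r\to\infty$, the numbers $\mu|k|$ with $k\in\Lambda$ and $|k|\le r$ become equidistributed modulo one, uniformly in $1\le\mu\le r^A$.
\end{lemma}

\begin{proof}
By Weyl's criterion, and since $A$ is arbitrary, it suffices to show that $\sum_{|k|\le r}\e(\mu|k|)=o(r^d)$. Let $j\ge2$ be the least integer for which $\Theta:=\mu r^{1-j}\le r^{-1/2}$. Then $j$ is bounded and $\Theta\ge r^{-3/2}$.

Split the sum along $O(r^{d-1})$ lines parallel to a fixed primitive vector. On a line at distance $l>0$ from the origin, $|k|=lf(v/l)$, where $f(s)=\sqrt{1+s^2}$ and $v$ runs over an arithmetic progression. The function $f^{(j)}$ has finitely many zeros. Given $\eta>0$, discard the points for which $l\le\eta r$ or $v/l$ is within $\eta$ of a zero. They number $O(\eta r^d)+o(r^d)$.

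The rest of each line consists of boundedly many intervals. On each of them, the $j$th derivative of the phase has modulus comparable to $\Theta$, with constants depending on $\eta$. Van der Corput's derivative test \cite[Theorems 5.9, 5.11, 5.13]{Tit86} bounds the sum over such an interval by
\[
C_\eta\big(r\,\Theta^{1/(2^j-2)}+r^{1-2^{2-j}}\Theta^{-1/(2^j-2)}\big)=o(r).\qedhere
\]
\end{proof}

For $b=(b_1,\dots,b_d)$ with positive entries, write $\xi/b:=(\xi_1/b_1,\dots,\xi_d/b_d)$.

\begin{lemma}[Counting in boxes of large volume]\label{lem:lln}
Fix $V$, a vector $w\in\R\nu_d$ and a periodic function $\phi$ on $\Lambda$. Let $b$ depend on $\lambda$ so that $R:=(b_1\cdots b_d)^{1/d}\to\infty$ and $b_j\le\lambda^{-\delta/2}b_d$ for $j<d$. Let $f$ be supported in $[-2,2]^d$, with Lipschitz constant bounded independently of $\lambda$. Then
\[
\E\Big|R^{-d}\sum_{k\in\Lambda_*}\phi(k)f(\rho k/b)\,\e(\lambda w\cdot\rho k)-\frac{\bI_{\{w=0\}}}{\zeta(d)}\,\M_k\phi\int f\Big|\to0.
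\]
\end{lemma}

\begin{proof}
We first prove convergence in probability. Put $b':=b/R$. The lattice $\Delta:=\{\rho k/b':k\in\Lambda\}$ has covolume one, and $f(\rho k/b)=f(v/R)$ for the point $v\in\Delta$ corresponding to $k$. By Lemma \ref{lem:first}, $\P(\sys(\Delta)<\eta)\le C\eta^d$. We may therefore assume that $\sys(\Delta)\ge\eta$. By Minkowski's theorem, $\Delta$ then has a basis of vectors of length at most $C_\eta$.

Remove the primitivity condition by M\"obius inversion over the sublattices $q\Lambda$. After division by $R^d$, the terms with $q>J$ contribute $O_\eta(\sum_{q>J}q^{-d})$. For $q\le J$, expand the periodic functions $\phi\,\bI_{q\Lambda}$ in characters $\e(k\cdot a)$, where $a\in m^{-1}\Gamma/\Gamma$ for a fixed $m$. We are reduced to sums
\[
S:=R^{-d}\sum_{v\in\Delta}f(v/R)\,\vartheta(v),\qquad \vartheta(v):=\e(k\cdot a+\lambda w\cdot\rho k).
\]
If $a=0$ and $w=0$, this is a Riemann sum, equal to $\int f+O_\eta(1/R)$. These terms give the stated main term as $J\to\infty$, because the same inversion in large balls computes $\M_k\phi/\zeta(d)$. In general, a shift of the summation variable by $v_0\in\Delta$ with $|v_0|\le R$ shows that
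\begin{equation}\label{shift}
|1-\vartheta(v_0)|\,|S|\le C_\eta|v_0|/R.
\end{equation}
If $w=0$ and $a\ne0$, some basis vector has $|1-\vartheta(v_0)|\ge1/m$, so $S\to0$.

If $w\ne0$, let $v_0$ be $m$ times a basis vector. Write $\|\cdot\|$ for the distance to $\Z$, and let $K:=\{|\xi_j|\le mC_\eta b'_j\text{ for all }j\}$, a box of fixed volume. By \eqref{shift}, it suffices to show that
\begin{equation}\label{anti}
\limsup_{\lambda\to\infty}\E\,\#\{k\ne0:\rho k\in K,\ \|\lambda w\cdot\rho k\|<\eta'\}\le C\eta'
\end{equation}
for all $\eta'>0$, with $C$ independent of $\eta'$. As in \eqref{radial}, this expectation equals
\[
\int_{S^{d-1}}\#\big\{k:0<|k|\le r_K(\omega),\ \big\|\lambda(w\cdot\omega)|k|\big\|<\eta'\big\}\,d\omega.
\]
The directions with $r_K(\omega)\le\eta'b'_d$ contribute at most $C|K\cap\{|\xi_d|\le\eta'b'_d\}|\le C\eta'$. For the other directions, $|\omega_j|\le Cb'_j/(\eta'b'_d)\to0$ when $j<d$, so $\lambda|w\cdot\omega|$ is comparable to $\lambda$. Also $r_K(\omega)\ge\eta'b'_d\ge\eta'\lambda^{\delta/4}$. By Lemma \ref{lem:vdc}, these directions contribute at most $(2\eta'+o(1))|K|$. This proves \eqref{anti}, and hence convergence in probability.

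It remains to check uniform integrability. The normalized sum is bounded by $CY$, where
\[
Y:=(4R)^{-d}\,\#\{k\in\Lambda\setminus\{0\}:\rho k/b\in[-2,2]^d\}.
\]
The Riemann sum argument gives $Y\to1$ in probability. The number of points of $\Lambda$ in a ball of radius $r$ is its volume plus $O(1+r^{d-1})$, so \eqref{radial} and H\"older's inequality give $\E Y\to1$. Since $Y\ge0$, it follows that $Y\to1$ in $L^1$.
\end{proof}

\subsection{Averaging over a short rotation}

\begin{proof}[Proof of Lemma \ref{lem:average}]
For $i<d$, let $X^{(i)}$ be the skew-symmetric map with $\nu_d\mapsto\nu_i$ and $\nu_i\mapsto-\nu_d$ that annihilates the other frame vectors. The hypothesis on $s_0$ and $s_1$ leaves two cases.

\emph{Case 1: $w\ne0$ and $s(w,t)\ge s_0(t)+G$.} If $w\notin\R\nu_d$, choose $i<d$ with $w_i\ne0$. Otherwise let $i=d-1$. Take $X=X^{(i)}$. Along its flow, the phase $\lambda w\cdot\xi$ has derivative $\lambda(w_i\xi_d-w_d\xi_i)$, whose modulus on $B^\circ$ is comparable to $e^{s(w,t)}$.

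In rescaled coordinates, the rotations in $\bar F$ are $I+O(U/T)$. They change the amplitude $a$ by $O(U/T)$. For $\xi\in B^\circ$, they change the phase by $c(\xi)U\varphi+O(U^2/T)$, where $|c(\xi)|$ is bounded above and below by positive constants. Integration against $h$ shows that each $k$ contributes $O(1/U+U^2/T)$ to $\bar F$. It contributes nothing unless $\rho k\in2B$. Hence $\E|\bar F|=o(p)$ by Lemma \ref{lem:first}.

\emph{Case 2: $w=0$, or $w\in\R\nu_d$ and $s_0(t)\ge s_1(t)+G$.} Now $s(w,t)=t_d-t_1$. Take $X=X^{(1)}$. The angles of rotation are at most
\[
\theta:=Ue^{t_1-t_d}\le CU\lambda^{-\delta}.
\]
Only points with $|\bar\xi_1|\le3U$ and $|\bar\xi_j|\le2$ for $j>1$ contribute, and their expected number is $O(Up)$. On this box, in rescaled coordinates, the rotation agrees up to $O(U\theta^2)$ with the shear $\bar\xi_1\mapsto\bar\xi_1+U\varphi\bar\xi_d$. It moves $\xi_d$ by $O(e^{t_d}\theta^2)$. If $w\ne0$, it therefore changes the phase by
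\[
O(U^2e^{L+2t_1-t_d})=O(U^2e^{s_1(t)-s_0(t)})=O(U^2/T).
\]
Replacing the rotation by the shear thus costs $O(U^2\theta^2+U^3/T)\,p=o(p)$ in $L^1$.

Write $a(k,\xi)=\bar a(k,\bar\xi)$, and put $b:=(Ue^{t_1},e^{t_2},\dots,e^{t_d})$. After the substitution $v=\bar\xi_1+U\varphi\bar\xi_d$, the average over shears becomes
\[
\frac1U\sum_{k\in\Lambda_*}f(k,\rho k/b)\,\e(\lambda w\cdot\rho k),
\]
where
\[
f(k,y):=\int\bar a(k,v,y_2,\dots,y_d)\,h\Big(\frac{v/U-y_1}{y_d}\Big)\frac{dv}{y_d}.
\]
Since $y_d\ge e^{-2}$ on the support of $\bar a$, the function $f$ is uniformly Lipschitz. It is supported in $[-2,2]^d$, and $\int f\,dy=\int\bar a\,d\bar\xi$. Moreover $b_1\cdots b_d$ is comparable to $Up=L$, and $b_j\le\lambda^{-\delta/2}b_d$ for $j<d$.

Apply Lemma \ref{lem:lln} to each class of $k$ modulo $Q\Lambda$. The main term is $m_F$, and the error in $L^1$ is $o(b_1\cdots b_d/U)=o(p)$. The estimate is uniform because Lemma \ref{lem:lln} allows $b$ and $f$ to vary with $\lambda$.
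\end{proof}

\end{document}
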